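# De Rham local systems become semistable on étale coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Zhu conjectured that a de Rham $p$-adic local system becomes semistable at all classical points after a finite étale cover. We prove this for all smooth algebraic curves, for smooth affinoids of any dimension, and in rank two on any smooth quasi-projective variety. In arbitrary rank on a smooth quasi-projective variety, we prove the conjectured variant in which the cover is a covering space in de Jong's sense. We also give a counterexample to Shankar's conjecture on the rigidity of potential crystallinity.

## 1. Introduction

Let $K/\mathbb Q_p$ be finite. Following Faltings, Liu, Yang and Zuo [LYZ] attach logarithmic crystalline local systems to logarithmic Fontaine–Faltings modules. The basic converse question is how far an arbitrary de Rham local system is from being log crystalline, that is, semistable. Over a point, the $p$-adic monodromy theorem of Berger, André, Kedlaya and Mebkhout says that a finite extension suffices. In families there is the following conjecture.

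**Conjecture** (Liu–Zhu [LZ, Remark 1.4]). *A de Rham $\mathbb Z_p$-local system on $X$ becomes semistable at every classical point after pullback to a finite étale cover of $X$.*

The best previous results are these.

- Shimizu treated a neighbourhood of a classical point [Sh2], and local systems with a single Hodge–Tate weight [Sh1].
- Du [Du] obtained semistability on an étale cover of a dense open subset.
- Diao, Moon and Yao [DMY] treated projective curves, with a finite cover that may be *ramified*.
- The preprint [II] proves the *étale-local* statement in all dimensions. It also records a conjecture that a covering space in the sense of de Jong suffices, even for $\mathbb Q_p$-local systems.

**Theorem A.** *The Liu–Zhu conjecture holds in each of the following cases.*

1. *$X$ is a smooth affinoid over $K$, of any dimension.*
2. *$X$ is a smooth algebraic curve over $K$, proper or not.*
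3. *$X$ is a smooth quasi-projective variety over $K$, and all irreducible constituents of $\mathbb L|_{X_{\bar K}}\otimes\overline{\mathbb Q}_p$ have rank at most $2$, where $\mathbb L$ is the given local system.*

For a projective curve, combine this with [LZ] and the pointwise criterion [GY, Theorem 1.1]. A local system that is de Rham at one point then becomes, on a finite étale cover, associated with a log $F$-isocrystal on a semistable model.

A *de Jong covering* [dJ] is a map of Berkovich spaces which, over an open neighbourhood of each point, is a disjoint union of finite étale maps.

**Theorem B.** *Let $X$ be a smooth Stein space over $K$, or the analytification of a smooth quasi-projective variety. Every de Rham $\mathbb Q_p$-local system on $X$ becomes semistable at all classical points on a surjective de Jong covering of $X$.*

Shankar conjectured that on a smooth projective variety with good reduction, a local system that is potentially crystalline at one classical point is so at all of them. This is false.

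**Theorem C.** *For every $p$ there are a smooth projective curve $\mathcal X/\mathbb Z_p$ with geometrically connected fibres, an abelian scheme $B$ over $X=\mathcal X_{\mathbb Q_p}$, and closed points $x_0,x_1\in X$, such that $B_{x_0}$ has potentially good reduction and $B_{x_1}$ does not. Thus $T_pB$ is potentially crystalline at $x_0$ and not at $x_1$.*

Theorem C contradicts Theorem 1.5 of the preprint [DY], which asserts Shankar's conjecture. It does not affect [DY, Theorem 1.1], which assumes semistability everywhere. Its proof in §8 is elementary and independent of the rest of this paper.

**Scope.** We do not prove the finite étale conjecture in general. It remains open, for example, in rank at least three on projective surfaces. Theorems A and B take the local theorem of [II] as an input, and our contribution is the passage from local to global. For projective $X$ in Theorem A(2) and (3), the local theorem of [DMY] is enough.

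**Methods and credit.** On affinoids we perturb equations by high $p$-power maps, a device of Abhyankar, Kedlaya and Achinger [Ach]. On projective curves we use resolution of nonsingularities [MT], together with Kummer torsors attached to loops as in Lepage's work. This gives Theorem 5.1, which says that the Galois group of every Berkovich point injects into the fundamental group.

With results of Pop–Stix and Koenigsmann, Theorem 5.1 implies the $p$-adic section conjecture. A proof of that conjecture has been announced by OpenAI (see the introduction of arXiv:2610.24986). We have not seen it, and it may well contain Theorem 5.1 and the covers of Lemma 5.2. We claim no priority for these two statements and include full proofs.

**Conventions.** Analytic spaces are strictly analytic Berkovich spaces, and $\mathcal H(x)$ is the completed residue field at $x$. Covers are surjective and may include a finite extension of $K$. We say that $\mathbb L$ is *good* on $Y\to X$ if its pullback is semistable at all classical points of $Y$. Goodness is preserved by further pullback.

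We use the rigidity theorem of [LZ] freely: on a connected smooth space, a local system that is de Rham at one classical point is de Rham, with constant Hodge–Tate weights.

## 2. The local theorem in terms of residue fields

**Local theorem** ([II, Theorem 1.4]). *Let $\mathbb L$ be a de Rham local system on a smooth affinoid $U$. There are finitely many jointly surjective maps of affinoids $V_j\to U$, étale in the rigid sense, such that $\mathbb L$ is good on each $V_j$.*

This applies to $\mathbb Q_p$-local systems, since they have lattices étale locally.

Let $E/\mathcal H(x)$ be a finite Galois extension. We say that a finite étale cover $Y\to X$ *absorbs $E$ at $x$* if $E$ embeds over $\mathcal H(x)$ in $\mathcal H(y)$ for every $y$ above $x$. For a Galois cover it suffices to check one $y$.

**Lemma 2.1.** *Let $\mathbb L$ be de Rham on $X$, a smooth affinoid or the analytification of a smooth variety. For every $x\in X$ there is a finite Galois extension $E_x/\mathcal H(x)$ with the following property. If $Y\to X$ absorbs $E_x$ at $x$, then $\mathbb L$ is good on $Y_O$ for some open neighbourhood $O$ of $x$.*

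*Proof.* Apply the local theorem to an affinoid neighbourhood $U$ of $x$. By [Hub, Lemma 2.2.8] we may assume that each $V_j$ is a subdomain of a finite étale cover $\overline V_j\to U_j$, where $U_j\subset U$ is an affinoid subdomain. Choose $E_x$ to split the fibre of $\overline V_j$ at $x$ for every $j$ with $x\in U_j$.

Suppose that $Y$ absorbs $E_x$. A finite étale cover that splits at a point splits near that point [Ber, Theorem 3.4.1]. The map $Y\to X$ is closed and the $U_j$ are compact. So there is an open $O$, with $x\in O\subset U$, such that each $\overline V_j$ splits over $Y_{O\cap U_j}$.

Let $y'\in Y_O$ be classical, with image $x'$. Then $x'$ lifts to a classical point $v$ of some $V_j$, and $K(v)$ embeds in $K(y')$ over $K(x')$. Hence $\mathbb L$ is semistable at $y'$. ∎

## 3. Affinoids

**Lemma 3.1.** *Let $X$ be a reduced affinoid and $W\subset X$ a Weierstrass domain, possibly empty. Let $x\in X\setminus W$, and let $E/\mathcal H(x)$ be finite Galois. There is a finite étale cover of $X$ that absorbs $E$ at $x$ and has a section over $W$.*

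*Proof.* Put $A=\mathcal O(X)$. We may assume $d=[E:\mathcal H(x)]\ge2$. The fraction field of the image of $A$ is dense in $\mathcal H(x)$. By Krasner's lemma and rescaling, there is a polynomial
$$P(z)=z^d+a_1z^{d-1}+\dots+a_d\in A[z],\qquad |a_i|\le1\text{ on }X,$$
which at $x$ is the minimal polynomial of a generator of $E$.

Choose $h\in A$ with $|h|\le1$ on $W$ and $|h(x)|>1$. For an integer $M\ge1$ and a power $q$ of $p$, put
$$P_M(z)=z^d+\sum_{i=1}^d a_ih^{Mi}z^{d-i},\qquad Q(y)=P_M(y^q)+y/p.$$
Let $Y\to X$ be the finite flat cover $Q=0$. At every point of $Y$ we have
$$|y^q|\le\max(|h|^M,|p|^{-1}),\tag{3.1}$$
since otherwise $y^{qd}$ is strictly the largest term of $Q$.

*Choice of $M$.* Take $M$ with $H=|h(x)|^M\ge|p|^{-1}$. At a point of $Y$ above $x$, put $w=y^q/h^M$. By (3.1), $|y|\le H$ there, so
$$|P(w)|=H^{-d}|y/p|\le H^{-1}|p|^{-1}.$$
This tends to $0$ as $M\to\infty$, independently of $q$. For large $M$, Krasner's lemma shows that $\mathcal H(x)(w)$ contains a root of $P$, and hence contains $E$.

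*Choice of $q$.* Let $R$ bound the right side of (3.1) on $X$. On $Y$,
$$|Q'(y)-1/p|=|q\,y^{q-1}P_M'(y^q)|\le|q|R^d.$$
Choose $q$ with $|q|R^d\le1$. Then $Q'$ vanishes nowhere on $Y$, so $Y\to X$ is étale.

*The section.* The map $y\mapsto-pP_M(y^q)$ is a contraction of the unit ball of $\mathcal O(W)$. Its fixed point is a section over $W$. ∎

**Proposition 3.2.** *Let $\mathbb L$ be de Rham on a smooth affinoid $X$. Suppose that $\mathbb L$ is good on an open set $O$ containing a Weierstrass domain $W$. Then $\mathbb L$ is good on a finite étale cover of $X$ that has a section over $W$.*

*Proof.* For each $x\in X\setminus O$, Lemmas 2.1 and 3.1 give a finite étale cover that has a section over $W$ and is good above a neighbourhood of $x$. Finitely many of these neighbourhoods cover the compact set $X\setminus O$. Take the fibre product of the corresponding covers. ∎

The case $O=W=\emptyset$ is **Theorem A(1)**.

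## 4. Proof of Theorem B

We first show that finite étale covers extend from Weierstrass domains, provided that extra sheets are allowed.

**Lemma 4.1.** *Let $W$ be a Weierstrass domain in an affinoid $X$, and let $Y\to W$ be finite étale. There is a finite étale cover $T\to X$ such that $Y$ is isomorphic over $W$ to an open and closed part of $T_W$.*

*Proof.* By taking disjoint unions, we may assume that $X$, $W$ and $Y$ are connected. It suffices to show that the map of profinite fundamental groups $\pi_1(W)\to\pi_1(X)$ is injective. Indeed, every open subgroup of $\pi_1(W)$ is then its intersection with an open subgroup of $\pi_1(X)$.

We may therefore assume that $Y/W$ is Galois with group $G$. We must find a finite étale $X'\to X$ such that some component of $X'_W$ maps to $Y$ over $W$.

*Equations for $Y$.* Write $\mathcal O(Y)=\mathcal O(W)[z_1,\dots,z_r]/I$, and let $b\in\mathcal O(Y)^r$ be the image of $z$. By étaleness, $I/I^2\cong\bigoplus\mathcal O(Y)\,dz_i$. Choose $f_i\in I$ mapping to $dz_i$. Choose monic polynomials $g_i$ over $\mathcal O(W)$, all of the same degree, with $g_i(z_i)\in I$. For large $M\ge2$, the polynomials $F_i=f_i+g_i(z_i)^M$ have the shape
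$$z_i^d+(\text{terms of total degree}<d).\tag{4.1}$$
The system $F=(F_i)$ vanishes at $b$, and its Jacobian matrix there is the identity.

Let $\|\cdot\|$ be the maximum of the absolute values of the coordinates at a point. Choose $R_0\ge1$ and $0<\delta<1$ so that, at all points of $Y$ with values in complete fields,
$$\|b\|\le R_0,\qquad \|gb-b\|>\delta\ \ (1\ne g\in G),\qquad \|F(b+u)\|=\|u\|\ \ (\|u\|\le\delta).$$
Since $\mathcal O(X)$ is dense in $\mathcal O(W)$, there is a system $\widetilde F$ over $\mathcal O(X)$, of shape (4.1), with $\|\widetilde F(z)-F(z)\|<\delta$ over $W$ for $\|z\|\le R_0$. Choose $\epsilon\in K^\times$ with $|\epsilon|R_0<\delta$.

*The cover.* For a power $q$ of $p$, define $X'\to X$ by
$$\widetilde F(y^q)+\epsilon y=0,\qquad y^q=(y_1^q,\dots,y_r^q).$$
It is finite free by (4.1). If $R\ge1$ bounds the coefficients of $\widetilde F$, then $\|y^q\|\le R$ on $X'$, as in (3.1). The Jacobian matrix therefore differs from $\epsilon\cdot\mathrm{Id}$ by entries of size at most $|q|R^{d+1}$. For large $q$, the cover is étale.

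Let $\Omega\subset X'\times_XY$ be the locus $\|y^q-b\|\le\delta$. On $\Omega$,
$$\|y^q-b\|=\|F(y^q)\|=\|F(y^q)-\widetilde F(y^q)-\epsilon y\|<\delta.$$
So $\Omega$ is open and closed. Its $G$-translates are pairwise disjoint. Hence $\Omega$ maps isomorphically onto an open and closed part of $X'_W$, and this part maps to $Y$.

It remains to show that $\Omega\neq\emptyset$. Over a $\mathbb C_p$-point of $Y$, the equations
$$(1-\lambda)F(y^q)+\lambda\big(\widetilde F(y^q)+\epsilon y\big)=0$$
define a finite flat cover of the disc $|\lambda|\le1$. By the same inequality, the locus $\|y^q-b\|\le\delta$ is open and closed in this cover. It is nonempty over $\lambda=0$, so it is nonempty over $\lambda=1$. ∎

**The Stein case.** Write $X=\bigcup X_n$, where the affinoid $X_n$ is a Weierstrass domain in $X_{n+1}$ and lies in its interior. We construct good finite étale covers $Y_n\to X_{n+1}$, together with open and closed embeddings
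$$Y_n|_{X_n}\hookrightarrow Y_{n+1}|_{X_n}.\tag{4.2}$$

Proposition 3.2 gives $Y_1$. Given $Y_n$, Lemma 4.1 gives a finite étale cover $T\to X_{n+2}$ such that $Y_n$ is open and closed in $T|_{X_{n+1}}$. Then $W=Y_n|_{X_n}$ is a Weierstrass domain in $T$. It lies in the interior of $Y_n$, where $\mathbb L$ is good. Proposition 3.2 gives a good finite étale cover $Y_{n+1}\to T$ with a section over $W$. This section is (4.2).

For each $m$, the union $\varinjlim_{n\ge m}Y_n|_{X_m}$ is a disjoint union of good spaces, each finite étale over $X_m$. These unions glue to a good surjective de Jong covering $Y\to X$. Moreover, $Y$ is a disjoint union of finite étale spaces over every affinoid of $X$, since each affinoid lies in some $X_m$.

**The quasi-projective case.** Let $\mathbb D^n$ be the open unit polydisc. The Gross–Hopkins period map $\pi:\mathbb D^n\to\mathbb P^n$ is given by $n+1$ analytic functions over $\mathbb Q_p$ without common zero [GH]. It is a surjective de Jong covering [dJ, §7].

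Write $X=\overline X\setminus D$, with $\overline X\subset\mathbb P^n$ closed and $D$ an effective Cartier divisor with canonical section $s_D$. Choose $m$ such that $\mathcal O_{\overline X}(m)(D)$ is generated by sections $s_1,\dots,s_r$. The sections $s_j/s_D$ embed $X$ as a closed subvariety of the total space of $\mathcal O_{\mathbb P^n}(m)^{\oplus r}$.

The bundle $\pi^*\mathcal O(1)$ is trivial. Hence $X'=X^{\rm an}\times_{\mathbb P^n}\mathbb D^n$ is a smooth closed subspace of $\mathbb D^n\times\mathbb A^r$, and so is Stein. Let $Y\to X'$ be the good covering constructed above.

Each point of $X^{\rm an}$ has an affinoid neighbourhood $U$ over which $X'$ is a disjoint union of finite étale spaces. These spaces are affinoids. So $Y_U$ is also a disjoint union of finite étale spaces over $U$, and $Y\to X^{\rm an}$ is the required covering. ∎

## 5. Finite étale covers of projective curves

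**Theorem 5.1.** *Let $X/K$ be a smooth projective geometrically connected curve of genus at least $2$. Let $x\in X^{\rm an}$, and let $E/\mathcal H(x)$ be finite Galois. Then some finite étale cover of $X$ absorbs $E$ at $x$.*

In the next two lemmas we work with analytic curves over $\mathbb C_p$. All closed discs are assumed to lie in larger open discs.

Let $Y$ be a connected smooth projective curve of genus at least $2$. Call a point $z\in Y$ *essential* if it lies on a loop or if its residue curve has genus $g(z)>0$. Fix a prime $\ell\neq p$. We use three facts, of which the first two are standard consequences of semistable reduction (see [BPR]).

**(C1)** We have $g(Y)=b_1(Y)+\sum_z g(z)$. Every point of the stable skeleton is essential or separates two essential points. The second assertion holds because the stable skeleton has no leaves of genus zero.

**(C2)** If $z$ lies on a loop, cutting one branch of the loop at $z$ gives, for any $m$, a topological $\mathbb Z/m$-torsor. It is trivial on $Y\setminus\{z\}$ and has monodromy $1$ along the loop.

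If $g(z)>0$, there is an étale $\mathbb Z/\ell$-torsor that is trivial on $Y\setminus\{z\}$ and nontrivial at $z$. To obtain it, take a semistable model with smooth components. Lift a torsor on the special fibre that is nontrivial on the component of $z$ and trivial on the union of the other components.

**(C3)** (Resolution of nonsingularities [MT].) If $X$ is defined over a finite extension of $\mathbb Q_p$, every type 2 point of $X$ is the image of a point of the stable skeleton of a connected finite étale cover.

**Lemma 5.2.** *For every closed disc $D'\subset X$, there is a connected finite étale cover $T\to X$ of degree greater than $1$ with a section over $U=X\setminus D'$.*

*Proof.* By (C3), there are a connected finite étale cover $Y\to X$ and a point of its stable skeleton outside $Y_U$. We claim that some finite étale $P\to Y$ has a section over $Y_U$ that does not extend to $Y$.

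If $Y_U$ is disconnected, take $P=Y\sqcup Y$. If $Y_U$ is connected, then (C1) shows that some essential point $z$ lies outside $Y_U$. Take the nontrivial $\mathbb Z/\ell$-torsor that (C2) attaches to $z$. This proves the claim.

The Weil restriction $\mathrm{Res}_{Y/X}P$ is finite étale over $X$. It has a section over the connected set $U$ that does not extend to $X$. Let $T$ be the component containing the image of this section. ∎

**Lemma 5.3.** *Let $D=\{|t|\le1\}\subset X$ be a closed disc, and let $N\ge1$ be any integer. There are an annulus $A=\{\alpha<|t|<\beta\}\subset D$ and a finite étale cover $Y\to X$ such that $t$ has an $N$-th root on $Y_A$.*

*Proof.* Put $\kappa=|N|\,|p|^{1/(p-1)}$, so that $1+h$ has an $N$-th root whenever $|h|<\kappa$. Choose $r'<r<\kappa^2$ in $|\mathbb C_p^\times|$, and put
$$D'=\{|t|\le r'\},\qquad A_0=\{r\le|t|\le1\},\qquad A=\{r/\kappa<|t|<\kappa\}.$$
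Let $\eta$ be a type 3 point on the skeleton of $A$. Let $T\to X$ and $s:X\setminus D'\to T$ be given by Lemma 5.2.

*Step 1: a cover in which a copy of $A_0$ lies on a loop.* The complement of $\eta$ in $X$ consists of an open disc and an outer component $X^{\rm out}$. The set $T_1=s(X^{\rm out})$ is open in $T$, and $T_1\cup\{s(\eta)\}$ is compact. The point $s(\eta)$ has exactly two branches. So $T\setminus\{s(\eta)\}$ has exactly two components, $T_1$ and $T_2$.

The part $T_1$ contributes exactly $g(X)$ to the genus formula (C1) for $T$. Since $g(T)>g(X)>0$, each $T_j$ contains an essential point $z_j$.

No point of $s(A_0)$ is essential. Indeed, these points have genus zero, and a loop through one of them would pass through the separating point $s(\eta)$.

Let $P\to T$ be the sum of the $\mathbb Z/\ell$-torsors that (C2) attaches to $z_1$ and $z_2$. It is connected over $T_1$, connected over $T_2$, and trivial over $s(A_0)$. So $P\to X$ has a section $s'$ over $A_0$. Each of the $\ell$ points above $s(\eta)$ joins the two connected sets $P_{T_1}$ and $P_{T_2}$. Hence $s'(\eta)$ lies on a loop of $P$.

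*Step 2: a Kummer torsor.* By (C2), there is $c\in H^1(P,\mathbb Z/N)$ of exact order $N$ that vanishes on $P\setminus\{s'(\eta)\}$. Algebraic and analytic étale cohomology agree for the proper curve $P$ [Ber, §7.1]. By Poincaré duality, there is $\xi\in H^1(P,\mu_N)$ such that $c\cup\xi$ has exact order $N$.

Since $\operatorname{Pic}(A_0)=0$, the class $s'^*\xi$ is the Kummer class of a unit. Write this unit as
$$\lambda t^m(1+h),\qquad h=\sum_{j\ne0}h_jt^j,\qquad |h|<1\text{ on }A_0.$$
On $A$ we have $|h|\le\max(|t|,r/|t|)<\kappa$. So $\xi$ restricts on $s'(A)$ to the class of $t^m$.

Let $e=\gcd(m,N)$. Then $(N/e)\xi$ vanishes on $s'(A)$, while $c$ vanishes on $P\setminus\{s'(\eta)\}$. These two open sets cover $P$, so $(N/e)\,c\cup\xi=0$. Therefore $e=1$.

The total space of $\xi$ is thus a finite étale cover of $X$, and $t$ has an $N$-th root on one of its components over $A$. On a Galois cover $Y\to X$ that splits it, the same holds for every component over $A$. ∎

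*Proof of Theorem 5.1.* If $x$ is classical, extend $K$. Otherwise $K(X)$ is dense in $\mathcal H(x)$. By Krasner's lemma there is a finite Galois cover of smooth projective curves $Z\to X$, possibly ramified, whose completed residue fields above $x$ contain $E$. Let $N$ be its degree.

Choose $\bar x\in X_{\mathbb C_p}$ above $x$. It is not a branch point. Choose disjoint closed discs $D_i$ around the branch points, avoiding $\bar x$, with coordinates $t_i$ centred at those points. Take them so small that $Z$ is, over $D_i$, a disjoint union of Kummer covers $t_i^{1/e_i}$ with $e_i\mid N$.

Lemma 5.3 and a fibre product give annuli $A_i=\{\alpha_i<|t_i|<\beta_i\}$ and a finite étale cover $Y\to X_{\mathbb C_p}$ such that $Z\times_XY\to Y$ is trivial over each $Y_{A_i}$. Keep this cover of $Y$ outside the discs $|t_i|\le\alpha_i$. Glue it, along the $Y_{A_i}$, to the trivial cover of degree $N$ over the discs $|t_i|<\beta_i$.

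The result is a finite étale cover $Y'\to X_{\mathbb C_p}$ whose completed residue fields above $\bar x$ contain $E$. By GAGA and invariance of the fundamental group, $Y'$ descends to a finite extension of $K$.

Let $y'\in Y'$ lie above $\bar x$, and let $y'_{K'}$ be its image in the model over a large finite extension $K'$. Then $\mathcal H(y')$ is the completion of the algebraic extension $\bigcup_{K'}\mathcal H(y'_{K'})$ of $\mathcal H(x)$. By Krasner's lemma, $E\subset\mathcal H(y'_{K'})$ for some $K'$. A Galois closure over $X$ now absorbs $E$. ∎

## 6. Uniformity near a cusp

A punctured curve is not compact, so its cusps need a separate argument. The next result extends Shimizu's method [Sh2] from trivial to unipotent connections.

**Proposition 6.1.** *Let $\mathbb L$ be a de Rham $\mathbb Z_p$-local system of rank $n$ on a punctured disc $D^*$ over $K$. Suppose that $D_{\rm dR}(\mathbb L)\cong(\mathcal O^n,\ d+R\,dt/t)$ with $R\in M_n(K)$ nilpotent. Then $\mathbb L$ is good on $D^*_{K_1}$ for a finite extension $K_1$ that depends only on $K$ and $n$.*

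We use the period rings $B_{\rm st}\subset B_{\rm dR}$ of a complete discretely valued field $F$ with imperfect residue field [Bri], [Ohk]. They carry connections, and $B_{\rm st}$ depends on a Cohen subfield $F_0\subset F$. The ring $B_{\rm dR}$ and the horizontal subring $B_{\rm st}^\nabla$ are independent of $F_0$, and are unchanged by finite extensions of $F$. We also use two theorems.

- A de Rham representation of $G_F$ is potentially semistable (Morita; Ohkubo [Ohk]).
- A local system on the generic fibre of a connected smooth formal scheme is semistable if it is semistable at the Shilov point [DLMS, Theorem 1.1]. It is then semistable at all classical points.

*Proof. Choice of $K_1$.* Consider a finite group acting faithfully and linearly on an isocrystal of dimension at most $n^2$, commuting with Frobenius. The characteristic polynomials have coefficients in $\mathbb Q_p$, so the exponent of the group is bounded. By Burnside's theorem its order is at most some constant $c(n,p)$.

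Let $K_1$ be the compositum of the finitely many extensions of $K$ of degree at most $c(n,p)$. Since $G_K=I_K\rtimes\widehat{\mathbb Z}$, the group $I_{K_1}$ lies in every open subgroup of $I_K$ that is normal in $G_K$ and has index at most $c(n,p)$.

*Reduction to a Gauss point.* Let $a$ be a classical point of $D^*_{K_1}$, and put $K_2=K_1(a)$. Let $F$ be the completion of $K(t)$ for the Gauss norm of radius $|a|$, and put $F_2=FK_2$. Let $V$ be the rational stalk of $\mathbb L$ at this Gauss point. It is de Rham, with $D_{\rm dR}(V)=(F^n,\ d+R\,dt/t)$.

The circle $|t|=|a|$ has good reduction over $K_2$. By [DLMS], it suffices to show that $V$ is semistable over $F_2$.

Let $\mathcal K$ be the extension of $\mathbb Q_p$ by $\mathbb Q_p(1)$ given by the Kummer class of $t$. It is semistable over $F_2$, because $t=a\cdot(t/a)$ is a constant times a unit. Put
$$S=\operatorname{Sym}^{n-1}\mathcal K,\qquad H=\operatorname{Hom}(S,V).$$
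The connection on $D_{\rm dR}(S)$ is $d+J\,dt/t$, where $J$ is a nilpotent Jordan block of size $n$. Hence
$$\text{the images of the horizontal maps }D_{\rm dR}(S)\to D_{\rm dR}(V)\text{ span }D_{\rm dR}(V).\tag{6.1}$$

*Horizontal periods.* Choose a finite Galois extension $F'/F$ that contains $F_2$ and over which $V$ is semistable. Let $K'$ be the algebraic closure of $K$ in $F'$, and $K_0'$ its maximal subfield unramified over $\mathbb Q_p$. By Epp's theorem, after enlarging $K'$ we may assume that $F'$ and $K'$ have a common uniformizer. Then $F'=F'_0\otimes_{K_0'}K'$.

Put $M=(H\otimes B_{\rm st}^\nabla)^{G_{F'}}$. Taking horizontal sections in $D_{{\rm st},F'}(H)\otimes_{K_0'}K'=D_{{\rm dR},F'}(H)$ gives a $\operatorname{Gal}(F'/F)$-equivariant isomorphism
$$M\otimes_{K_0'}K'=\big(D_{\rm dR}(H)\otimes_FF'\big)^{\nabla=0}.\tag{6.2}$$

The constants of $d/dt$ in $F$ are $K$, so its constants in $F'$ are $K'$. The connection $D_{\rm dR}(H)$ is a successive extension of trivial connections over $F$. Therefore the finite group $\operatorname{Gal}(F'/FK')$ acts unipotently on (6.2), and hence acts trivially.

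Thus $M$ is an isocrystal of dimension at most $n^2$ with a semilinear action of $\operatorname{Gal}(K'/K)$. By the choice of $K_1$, the group $I_{K_2}$ acts trivially. By Hilbert's Theorem 90, $M$ is spanned over $K_0'$ by $M_2=M^{G_{F_2}}$.

Evaluation gives a map
$$M_2\otimes D_{{\rm st},F_2}(S)\longrightarrow D_{{\rm st},F_2}(V).$$
By (6.1), (6.2) and the semistability of $S$, its image spans $D_{{\rm dR},F'}(V)$ over $F'$. So $D_{{\rm st},F_2}(V)$ has dimension $n$, and $V$ is semistable over $F_2$. ∎

## 7. Proof of Theorem A(2) and (3)

We may replace $X$ by a finite étale cover and enlarge $K$. We keep $X$ geometrically connected and put $\Delta=\pi_1(X_{\bar K})$. We allow coefficients in a sufficiently large finite extension of $\mathbb Q_p$. Say that a local system *satisfies (LZ)* if it is good on some finite étale cover.

**Lemma 7.1.**

(a) *Let $\mathbb L$ be de Rham. Suppose that every irreducible constituent of $\mathbb L|_\Delta$ occurs in $\mathbb H|_\Delta$, where $\mathbb H$ satisfies (LZ). Then $\mathbb L$ satisfies (LZ).*

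(b) *Let $\chi$ be a continuous character of $\Delta$ fixed by an open subgroup of $G_K$. After enlarging $K$, it extends to a character $\tilde\chi$ of $\pi_1(X)$ satisfying (LZ).*

*Proof.* (a) The socle filtrations for $\Delta$ are stable under $\pi_1(X)$. Subquotients of semistable representations are semistable. By the monodromy theorem over a point, so are de Rham extensions of semistable representations. We may therefore assume that $\mathbb L|_\Delta$ and $\mathbb H|_\Delta$ are semisimple.

The $G_K$-representation $V=\operatorname{Hom}_\Delta(\mathbb H,\mathbb L)$ embeds in a stalk of $\mathbb H^\vee\otimes\mathbb L$. So it is de Rham, and hence potentially semistable. Evaluation gives a surjection $\mathbb H\otimes V\to\mathbb L$, which proves (a).

(b) Enlarge $K$ so that $G_K$ fixes $\chi$ and $X$ has a rational point. Then $\pi_1(X)=\Delta\rtimes G_K$, and we extend $\chi$ trivially on $G_K$. By rigidity, $\tilde\chi$ is de Rham with all Hodge–Tate weights zero at every classical point. By Sen's theorem, inertia at each classical point has finite image. On a finite étale cover the image of $\tilde\chi$ is torsion-free, and there $\tilde\chi$ is unramified at all classical points. ∎

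**Proof of Theorem A(2).** If $X$ is not hyperbolic, then $\Delta$ is abelian. The constituents of $\mathbb L|_\Delta$ form a finite set of characters permuted by $G_K$, and Lemma 7.1 applies.

Suppose that $X$ is hyperbolic. By [DLLZ, Theorem 3.2.7], $D_{\rm dR}(\mathbb L)$ extends to a logarithmic connection with rational exponents at the cusps. Pass to a finite étale cover such that the compactification $\overline X$ has genus at least $2$, the cusps are rational, and all exponents are integers.

By shearing and the $p$-adic Fuchs theorem for discs [Ked, §13.2], the connection has the form required by Proposition 6.1 on a small punctured disc around each cusp. After enlarging $K$, the local system is good on these punctured discs.

The complement of the corresponding open discs in $\overline X^{\rm an}$ is compact. For each of its points $x$, Theorem 5.1 gives a finite étale cover of $\overline X$ that absorbs $E_x$. By Lemma 2.1, $\mathbb L$ is good on this cover above a neighbourhood of $x$. Finitely many of these neighbourhoods suffice. Take the fibre product of the corresponding covers and restrict it to $X$. ∎

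**Proof of Theorem A(3).** We use the theorem of Corlette and Simpson [CS, Theorem 2]. Consider a Zariski-dense representation of the fundamental group of a smooth complex quasi-projective variety in $\mathrm{SL}_2(\mathbb C)$, quasi-unipotent at infinity. Either it factors through a map to a Deligne–Mumford curve, or it is the pullback of a tautological representation of a polydisc Shimura stack. In the second case it is a direct factor of the first cohomology of an abelian scheme.

Pass to a cover on which the geometric algebraic monodromy group of $\mathbb L$ is connected. The constituents of $\mathbb L|_\Delta$ then remain irreducible on all further covers. By Lemma 7.1, it suffices to show that each constituent $\sigma$ of rank two occurs, on some cover, in a local system satisfying (LZ).

On a further cover we have $\det\sigma\equiv1\pmod{p^3}$. Then $\chi=\exp(\frac12\log\det\sigma)$ is a character fixed by an open subgroup of $G_K$. Let $\tilde\chi$ be given by Lemma 7.1(b).

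The representation $\sigma_0=\sigma\otimes\chi^{-1}$ is Zariski-dense in $\mathrm{SL}_2$. It is quasi-unipotent at infinity, by Grothendieck's local monodromy theorem applied to $\mathbb L\otimes\tilde\chi^{-1}$. Identify $\bar K$ and $\overline{\mathbb Q}_p$ with $\mathbb C$, and apply [CS].

*The Shimura case.* The abelian scheme descends to a finite extension of $K$. Trivialize its $m$-torsion for some $m\ge3$ prime to $p$. By Raynaud's criterion, all its closed fibres then have semistable reduction. So its first $p$-adic cohomology $\mathbb H$ satisfies (LZ), and $\sigma$ occurs in $\mathbb H\otimes\tilde\chi$.

*The curve case.* Zariski density forces the Deligne–Mumford curve to be hyperbolic, so it has a finite étale cover by a curve. After passing to covers and enlarging $K$, we obtain a map $f:X\to C$ to a smooth curve that is surjective on geometric fundamental groups and through which $\sigma_0$ factors.

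Let $\mathbb L'$ be the graded object of the $\Delta$-socle filtration of $\mathbb L\otimes\tilde\chi^{-1}$. Its invariants under $\ker(\pi_1(X)\to\pi_1(C))$ have the form $f^*\mathbb M$, and they contain $\sigma_0$ geometrically. By rigidity, $\mathbb M$ is de Rham. By Theorem A(2), it satisfies (LZ). Finally, $\sigma$ occurs in $f^*\mathbb M\otimes\tilde\chi$. ∎

## 8. Proof of Theorem C

The key point is that a curve with good reduction can remove the ramification of any Belyi map, even when $p$ divides the ramification indices. The construction is of Godeaux–Serre type.

**Lemma 8.1.** *For every $N\ge1$ there are a smooth projective curve $\mathcal X/\mathbb Z_p$ with geometrically connected fibres and a nonconstant map $f:\mathcal X_{\mathbb Q_p}\to\mathbb P^1$ whose ramification indices over $0,1,\infty$ are all divisible by $N$.*

*Proof.* Let $\Phi\subset\mathbb P^2_{\mathbb Z_p}$ be the Fermat curve $w_0^N+w_1^N+w_2^N=0$. Give $\mathbb P^5$ the coordinates $u_i,v_i$ for $i=0,1,2$. Let $(\zeta_1,\zeta_2)\in\mu_N^2$ multiply $w_i,u_i,v_i$ by $\zeta_i$, where $\zeta_0=1$. The quotient
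$$Q=(\Phi\times\mathbb P^5)/\mu_N^2$$
is projective of relative dimension $6$ over $\mathbb Z_p$. It maps to the line $y_0+y_1+y_2=0$ by $f=(w_0^N:w_1^N:w_2^N)$. Identify this line with $\mathbb P^1$ so that the points $y_i=0$ are $0,1,\infty$.

Let $Q^\circ\subset Q$ be the open set where $(u_i,v_i)\ne(0,0)$ for all $i$. Its complement has fibres of dimension $4$. The set $Q^\circ$ is covered by the chart $w_0u_0u_1u_2\neq0$ and the charts obtained from it by permuting indices and exchanging some $u_i$ with $v_i$. On this chart put
$$\alpha_i=(u_i/u_0)^N,\qquad z_i=\frac{w_iu_0}{w_0u_i}\quad(i=1,2),\qquad b_j=v_j/u_j\quad(j=0,1,2).$$
The ring of invariants is
$$\mathbb Z_p[\alpha_1^{\pm1},\alpha_2^{\pm1},z_1,z_2,b_0,b_1,b_2]\big/\big(1+\alpha_1z_1^N+\alpha_2z_2^N\big).$$
This ring is smooth over $\mathbb Z_p$. Indeed, the partial derivatives of the equation with respect to $\alpha_1$ and $\alpha_2$ are $z_1^N$ and $z_2^N$, and these have no common zero on it. Moreover $f=(1:\alpha_1z_1^N:\alpha_2z_2^N)$ on the chart. So $Q^\circ$ is smooth over $\mathbb Z_p$, and on $Q^\circ$ each of $f^*(0)$, $f^*(1)$ and $f^*(\infty)$ is $N$ times a Cartier divisor.

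Embed $Q$ in projective space. By Poonen's Bertini theorem [Poo, Theorem 1.2], choose five hypersurfaces over $\mathbb F_p$ in succession. We require each to be transverse to the part of $Q^\circ_{\mathbb F_p}$ cut out so far, and to contain no component of what remains of the complement. Together they cut out a smooth projective curve inside $Q^\circ_{\mathbb F_p}$.

Lift their equations to $\mathbb Z_p$, and let $\mathcal X\subset Q$ be the resulting intersection. By properness and the Jacobian criterion, $\mathcal X$ lies in $Q^\circ$ and is a smooth curve over $\mathbb Z_p$.

Its geometric generic fibre is connected, being the intersection of an irreducible projective sixfold with five hypersurfaces. Hence the geometric special fibre is connected too. Every fibre of $f$ on $Q$ has dimension at least $5$, so it meets $\mathcal X$. Thus $f$ is nonconstant on $\mathcal X_{\mathbb Q_p}$, and it has the required ramification. ∎

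*Proof of Theorem C.* Consider the fine moduli space over $\overline{\mathbb Q}$ of principally polarized abelian surfaces with symplectic level $3$ structure. It is a smooth connected threefold, and its Satake boundary has dimension $1$.

Choose points $y_0$ and $y_1$ corresponding to $E_0^2$ and $E_1^2$, where $E_0$ and $E_1$ are elliptic curves with $j$-invariants $0$ and $1/p$. Two general hypersurfaces of large degree through $y_0$ and $y_1$ cut out a smooth connected projective curve $Y_0$ that misses the boundary. Let $\mathcal A\to Y_0$ be the universal abelian surface. At every place above $p$, the fibre $\mathcal A_{y_0}$ has potentially good reduction and $\mathcal A_{y_1}$ does not.

Choose a nonconstant function $h$ on $Y_0$ whose only pole is $y_0$. Belyi's algorithm gives a *polynomial* $b$ such that $\beta=b\circ h$ is unramified outside $0,1,\infty$. In particular,
$$\beta^{-1}(\infty)=\{y_0\}.$$
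Define all these objects over a finite extension of $\mathbb Q_p$, and view $\beta$ as a finite map $Y_0\to\mathbb P^1_{\mathbb Q_p}$. Let $N$ be a common multiple of its ramification indices. Take $f:X=\mathcal X_{\mathbb Q_p}\to\mathbb P^1$ from Lemma 8.1.

By Abhyankar's lemma, the normalization $Y$ of $X\times_{\mathbb P^1}Y_0$ is finite étale over $X$. So
$$B=\operatorname{Res}_{Y/X}(\mathcal A_Y)$$
is an abelian scheme over $X$. Its geometric fibre at $x$ is the product of the fibres of $\mathcal A_Y$ above $x$.

Choose $x_0\in f^{-1}(\infty)$. All points of $Y$ above $x_0$ map to $y_0$, so $B_{x_0}$ has potentially good reduction. Choose $x_1\in f^{-1}(\beta(y_1))$. Then $\mathcal A_{y_1}$ is a geometric factor of $B_{x_1}$, so $B_{x_1}$ does not have potentially good reduction.

Finally, an abelian variety has potentially good reduction if and only if its $p$-adic Tate module is potentially crystalline [CI]. ∎

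**Remark 8.2.** The same phenomenon can be seen by hand on the closed unit disc, where [DY] also expects rigidity. Over a suitable $K$, choose $\epsilon,c\in K$ and $\rho>1$ with $|p|\rho^{p+1}<|\epsilon|<1$ and $|c|=\rho^{-p}$. The map
$$t=c\,(u^p+u^{-p}+\epsilon u)$$
is finite étale from the annulus $\rho^{-1}\le|u|\le\rho$ onto the disc $|t|\le1$. The Kummer extension of $u$ is potentially crystalline exactly where $|u|=1$. Its pushforward is therefore potentially crystalline exactly at the classical points with $|t|\le|c|$.
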